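\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\fib}[1]{\langle #1\rangle_k}

\title[Convergence of fractional minimal surfaces]{Convergence of fractional minimal surfaces to classical minimal surfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider arbitrary critical points of the $s$-fractional perimeter on a closed Riemannian manifold of dimension $d\ge2$. We prove that, if the scaled energies stay bounded as $s\to1^-$, then a subsequence converges to a stationary integral varifold. No stability or regularity is assumed.

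For critical points which arise from the fractional Allen--Cahn equation with bounded Morse index, and $d\ge3$, we prove that the limit is a smooth embedded minimal hypersurface outside a set of dimension at most $d-8$, with the same index bound.

In particular, the nonlocal min-max surfaces of Caselli, Florit-Simon and Serra converge to classical minimal hypersurfaces with optimal regularity in every dimension $d\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the passage from nonlocal to local perimeters at the level of critical points. For $0<s<1$, the $s$-fractional perimeter of $E\subset\R^d$, introduced in \cite{CRS}, is
\[
\int_E\int_{E^c}\frac{1}{|x-y|^{d+s}}\ud y\ud x .
\]
Multiplied by $1-s$, it $\Gamma$-converges to a multiple of the perimeter as $s\to1^-$ \cite{ADM}. De Luca, Kubin and Ponsiglione \cite{DKP} reach the same limit from the range $s\ge1$ by truncating the kernel. They also prove convergence of the first variations on $C^2$ sets, and of the corresponding level set flows.

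Results of this kind control minimizers, uniformly smooth sets, and evolutions with a comparison principle. They do not describe the limit of general solutions of the Euler--Lagrange equation, the \emph{$s$-minimal surfaces}. These may be unstable and singular, and may have several sheets which collapse onto each other. The question has become central since Caselli, Florit-Simon and Serra \cite{CFS} constructed infinitely many $s$-minimal surfaces in every closed manifold by min-max, and proposed them as an approximation of classical minimal surfaces.

The limit of minimizers is well understood \cite{ADM,CV}. In dimension three, Chan, Dipierro, Serra and Valdinoci \cite{CDSV} proved curvature and separation estimates for stable surfaces which are uniform as $s\to1$. Building on them, Florit-Simon \cite{FS} proved convergence of the min-max surfaces to smooth minimal surfaces, again in dimension three. To our knowledge, the corresponding convergence has been open in general dimension, and the integrality of the limit of general critical points has been open in every dimension. For the Allen--Cahn approximation these are the theorems of Tonegawa--Wickramasekera and Guaraco \cite{TW,Gu}, and of Hutchinson--Tonegawa \cite{HT}. We prove both statements (Theorems \ref{main} and \ref{mainindex}).

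The difficulty is that the energy is spread over about $(1-s)^{-1}$ dyadic scales. The normalized energy per unit area of a slab of width $\ell$ is about $2\ell^{1-s}$, and this can converge to any number in $[0,2]$. The Ginzburg--Landau energy has the same feature. Its critical points converge to stationary rectifiable varifolds \cite{BBO}, but Pigati and Stern \cite{PS} showed that these need not be integral. We must therefore use the equation to exclude sheets which are exponentially close. The paper is organized as follows.

\vskip5pt
Section \ref{sc:set} contains the definitions and the statements. In Section \ref{sc:comp} we obtain a stationary rectifiable limit from the extension of Caffarelli and Silvestre \cite{CS} and the monotonicity formula of \cite{CRS,MSW,CFS2}.

\vskip5pt
Section \ref{sc:flat} is the core of the paper. We show that $\sqrt{1-s}$ is a threshold for the flatness of an $s$-minimal surface. Below the threshold, a Pohozaev identity forces the density to be exactly one (Proposition \ref{single}). Above it, the flatness improves unless the surface splits into several sheets (Proposition \ref{decay}). The second argument is a harmonic approximation in the tradition of Allard \cite{A72}. It uses his strong constancy lemma \cite{A86}, and a mean value inequality modelled on that of Michael and Simon \cite{MS}.

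\vskip5pt
In Section \ref{sc:int} we find a long range of scales in which almost no splitting occurs, and we deduce integrality.

\vskip5pt
In Section \ref{sc:ind} we treat surfaces of bounded index and apply our results to min-max. Here we adapt arguments developed for the Allen--Cahn equation in \cite{TW,Le,Ga}, and we conclude by the regularity theorem of Wickramasekera \cite{W}.

\vskip5pt
The convergence we prove is in the sense of varifolds and in the Hausdorff distance. We do not obtain higher dimensional versions of the curvature estimates of \cite{CDSV}. Since we rely on the extension, we do not treat the truncated kernels of \cite{DKP}.

\vskip10pt
{\bf Notation:} $(M,g)$ is a closed connected Riemannian manifold of dimension $d\ge2$, and
\[
n:=d-1,\qquad a:=1-s\in(0,\tfrac12].
\]
Points of $M\times[0,\infty)$ are written $X=(x,z)$, and $M$ is identified with $\{z=0\}$. We write $B(x,r)$ for balls of $M$ or $\R^d$, $B^+(x,r)$ for the half-ball centered at $(x,0)$, and $B'(x',r)$ for balls of $\R^n$. The volume of $B'(0,1)$ is $\omega_n$. The boundary $\partial E$ is the set of points all of whose neighborhoods meet both $E$ and $E^c$ in positive measure, and we take $\chi_E$ locally constant outside $\partial E$. For a varifold $V$, $\|V\|$ is its weight, $\reg V$ is the set of points near which $\spt\|V\|$ is a smooth embedded hypersurface, and $\sing V:=\spt\|V\|\setminus\reg V$. The constants $c,C>0$ may change from line to line and never depend on $s$.

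\section{Fractional minimal surfaces}\label{sc:set}

Let $E\subset M$ with $\chi_E\in H^{s/2}(M)$. Its \emph{extension} $U:M\times(0,\infty)\to[0,1]$ minimizes $\int z^a|\nabla U|^2$ among the functions with trace $\chi_E$. It satisfies (see \cite{CS,CFS2})
\[
\Div(z^a\nabla U)=0,\qquad \int z^a|\nabla U|^2=\beta_s\|(-\Delta)^{s/4}\chi_E\|_{L^2(M)}^2,
\]
where $\beta_s\to1$ as $s\to1$. We define the energy measure and the normalized $s$-perimeter by
\begin{equation}\label{defmu}
\mu:=\pi a\,z^a|\nabla U|^2\ud x\ud z,\qquad \cP_s(E):=\mu(M\times(0,\infty)).
\end{equation}
Up to a factor bounded above and below, $\cP_s$ is $1-s$ times the fractional perimeter of \cite{CFS}. In the Euclidean setting, the same energy identity shows that every compactly supported $\Psi$ on $\R^d\times[0,\infty)$ with trace $\psi$ satisfies
\begin{equation}\label{trace}
\pi\int z^a|\nabla\Psi|^2\ge\frac{\gamma_s}{2}\int_{\R^d}\int_{\R^d}\frac{|\psi(x)-\psi(y)|^2}{|x-y|^{d+s}}\ud y\ud x,\qquad\lim_{s\to1}\gamma_s=\frac1{\omega_n}.
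\end{equation}

The set $E$ is \emph{$s$-minimal} if $\frac{\mathrm d}{\mathrm dt}\cP_s(\Phi_t(E))|_{t=0}=0$ for the flow $\Phi_t$ of every smooth vector field on $M$.

Let $Z$ be a smooth compactly supported vector field on $M\times[0,\infty)$ whose vertical component $Z^z$ vanishes at $z=0$, and let $\Phi_t$ be its flow. The energy of $U\circ\Phi_t^{-1}$ is at least $\cP_s(\Phi_t(E))$, with equality at $t=0$. If $E$ is $s$-minimal, its derivative at $t=0$ therefore vanishes. With $\xi:=\nabla U/|\nabla U|$, this reads
\begin{equation}\label{stat}
\int\cD Z\ud\mu=0,\qquad \cD Z:=\Div Z+a\frac{Z^z}{z}-2\,\xi\cdot\nabla_\xi Z .
\end{equation}
Since $\mu$ is absolutely continuous, \eqref{stat} extends to Lipschitz fields. We shall often use the product rule
\begin{equation}\label{prod}
\cD(fZ)=f\,\cD Z+S(\nabla f,Z),\qquad S(v,w):=v\cdot w-2(v\cdot\xi)(w\cdot\xi).
\end{equation}

Set $\nu:=\nabla_xU/|\nabla_xU|$. We associate with $E$ the $n$-varifold $V_E$ on $M$ given by
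\[
\int F\ud V_E:=2\pi a\int_{\{\nabla_xU\ne0\}}F(x,\nu^\perp)\,z^a|\nabla_xU|^2\ud x\ud z .
\]
For sequences $s_k$ and $E_k$ we write $a_k,U_k,\mu_k,V_k$ for the corresponding objects.

\begin{theorem}\label{main}
Let $s_k\to1^-$, and let $E_k\subset M$ be $s_k$-minimal with $\sup_k\cP_{s_k}(E_k)<\infty$. Up to a subsequence, there is an $n$-varifold $V$ on $M$ with the following properties.
\begin{itemize}
\item[(i)] (Compactness) $V_k\to V$ and $\mu_k\to\|V\|$ as measures, $\cP_{s_k}(E_k)\to\|V\|(M)$, and $\partial E_k\to\spt\|V\|$ in the Hausdorff distance.
\item[(ii)] (Stationarity) $V$ is stationary and rectifiable.
\item[(iii)] (Integrality) The density of $V$ is a positive integer $\|V\|$-almost everywhere.
\end{itemize}
\end{theorem}

For the second result we use the class introduced in \cite{CFS}. Let $W(v):=\frac14(1-v^2)^2$ and let $p\ge0$ be an integer. We write $E\in\cA^s_p$ if $2\chi_E-1$ is the strong $H^{s/2}(M)$ limit, along some sequence $\ep\to0$, of critical points $v_\ep:M\to(-1,1)$ of
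\begin{equation}\label{AC}
\frac12\|(-\Delta)^{s/4}v\|^2_{L^2(M)}+\ep^{-s}\int_MW(v)
\end{equation}
with Morse index at most $p$. It is proved in \cite{CFS} that such a set is $s$-minimal and has index at most $p$ in the following sense: every $(p+1)$-dimensional space of smooth vector fields on $M$ contains a nonzero field whose flow satisfies
\begin{equation}\label{index}
\frac{\mathrm d^2}{\mathrm dt^2}\cP_s(\Phi_t(E))\Big|_{t=0}\ge0 .
\end{equation}

\begin{theorem}\label{mainindex}
In Theorem \ref{main}, assume also that $E_k\in\cA^{s_k}_p$ for a fixed $p$. Then the following holds.
\begin{itemize}
\item[(i)] (Index) The second variation of area, acting on compactly supported normal fields on $\reg V$, has Morse index at most $p$.
\item[(ii)] (Regularity) The set $\sing V$ is empty if $3\le d\le7$, and has Hausdorff dimension at most $d-8$ if $d\ge8$. If $d=2$, then $V$ is a geodesic network with at most $p$ junctions.
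\end{itemize}
\end{theorem}

Sections \ref{sc:comp}--\ref{sc:int} contain the proof of Theorem \ref{main}, and Section \ref{sc:ind} that of Theorem \ref{mainindex}.

\section{Proof of compactness and stationarity}\label{sc:comp}

\subsection{Preliminary results}
For fixed $s$, estimates of the following type are known (see \cite{CRS,MSW,CFS2}). We include the proof because we need constants which do not depend on $s$.

\begin{lemma}\label{basic}
There are $r_0,a_0,c,C>0$, depending only on $M$, such that the following holds for every $s$-minimal set $E$ with $a\le a_0$.
\begin{itemize}
\item[(a)] For every $x\in M$, the function
\[
\Theta(x,r):=e^{Cr}\,\frac{\mu(B^+(x,r))}{\omega_nr^{n+a}}
\]
is nondecreasing on $(0,r_0]$. In particular $\Theta\le C\cP_s(E)$.
\item[(b)] If $x\in\partial E$ and $r\le r_0$, then $\Theta(x,r)\ge c$.
\item[(c)] Let $D(X):=\min\{\dist(X,\partial E),r_0\}$. For $z\le r_0$,
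\[
|U(x,z)-\chi_E(x)|\le C(z/D)^s,\qquad|\nabla U|\le Cz^{-a}D^{a-1}\le C/z .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\rho$ be the distance from $(x,0)$ and $R:=\rho\nabla\rho$. Then $\cD R=n+a+O(\rho^2)$ and $S(\nabla\rho,R)\le\rho$. We test \eqref{stat} with $\phi(\rho)R$, where $\phi$ is nonincreasing and approximates $\chi_{[0,r]}$. For $I(r):=\mu(B^+(x,r))$ this gives $(n+a-Cr^2)I(r)\le rI'(r)$, which proves (a).

(b) The Poincar\'e inequality of \cite{BBM} states that, for the unit ball $B\subset\R^d$,
\[
|E\cap B|\,|B\setminus E|\le Ca\int_{E\cap B}\int_{B\setminus E}|x-y|^{-d-s}\ud y\ud x .
\]
We combine it with \eqref{trace}, applied to a cutoff of $U$ in rescaled normal coordinates. It follows that, if $E$ fills exactly half of a small ball $B(y,\rho)$, then $1\le C(\Theta(y,2\rho)+a)$. Thus $\Theta(y,2\rho)\ge c$ if $a_0$ is small.

If $x\in\partial E$, then $B(x,r/2)$ contains density points of both $E$ and $E^c$. By continuity there is a half-filled ball with $y\in B(x,r/2)$ and $\rho\le r/4$. By (a), $\Theta(y,r/2)\ge c$, and (b) follows.

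(c) If $z\ge D/4$, this is the interior gradient estimate. If $z<D/4$, we may assume that the trace of $U$ vanishes on $B(x,D/2)$. Rescale this ball to have radius one. For a large constant $K$, the function $\dist(\cdot,x)^2+K(2z^s-z^2)$ is a supersolution in $B(x,1)\times(0,1)$, and it dominates $U$ on the boundary. This gives the first inequality. The second follows from the first and from the interior gradient estimate in the ball of radius $z/2$ around $X$.
\end{proof}

From now on $E_k$ is as in Theorem \ref{main}. We pass to subsequences without relabelling, and we often write $a$ for $a_k$.

By a \emph{blow-up} we mean the sequence $E_k$ seen in the metrics $g_k=r_k^{-2}g$, with $r_k\to0$, and in charts exhausting $\R^d$ in which $g_k$ converges smoothly to the Euclidean metric. The variable $z$ is rescaled in the same way. The measure $\mu_k$ is then computed with $g_k$, which multiplies it by $r_k^{-n-a}$. With this convention, \eqref{stat} and Lemma \ref{basic} are scale invariant.

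When the charts are normal coordinates centered at $x_k$, we speak of the blow-up \emph{at} $(x_k,r_k)$, and we call it \emph{fine} if $r_k\le a_k$. In a blow-up we compute $\cD Z$ with the Euclidean formulas. On compact sets this produces an error
\begin{equation}\label{err}
O\big(\ep_k(|Z|+|\nabla Z|)\big),\quad\text{where $\ep_k\to0$, and $\ep_k=a_k^2$ for a fine blow-up.}
\end{equation}

\subsection{Proof of Theorem \ref{main}(i) and (ii)}\label{ssc:lim}
Integration by parts and Lemma \ref{basic}(c) give, for $t\le r_0$,
\[
\mu_k(\{z>t\})=-\pi a\int_{\{z=t\}}t^aU_k\,\partial_zU_k\le Ca/t .
\]
Hence $\mu_k$ converges, with no loss of mass, to a measure $\mu_\infty$ on $M$. We may also assume that $V_k\to V$.

Let $\eta(z)$ be a cutoff equal to one near $z=0$, and let $\psi\in C^\infty(M)$. Testing \eqref{stat} with $z\eta(z)\psi(x)\partial_z$ gives
\begin{equation}\label{equi}
\int\psi\,(1-2\xi_z^2)\ud\mu_k\to0 .
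\end{equation}
Since $\|V_k\|$ is the projection of $2(1-\xi_z^2)\mu_k$, we obtain $\|V\|=\mu_\infty$. Testing with $\eta(z)Z_0(x)$, where $Z_0$ is a vector field on $M$, we find in the limit
\[
\int(\Div Z_0-\nu\cdot\nabla_\nu Z_0)\ud V=0 .
\]
Thus $V$ is stationary.

If $x$ is a limit of points of $\partial E_k$, then $\|V\|(B(x,r))\ge cr^n$ by Lemma \ref{basic}(b). If a ball misses $\partial E_k$ for infinitely many $k$, then it has zero $\|V\|$-measure by Lemma \ref{basic}(c). This proves the Hausdorff convergence, and it shows that the density of $V$ is at least $c$ on its support. By Allard's rectifiability theorem \cite{A72}, a stationary varifold with positive density is rectifiable. \qed

\medskip
The same argument applies locally to any blow-up. Thus every blow-up subconverges to a stationary rectifiable varifold in $\R^d$, with density at least $c$ on its support, and $\partial E_k$ converges locally to this support.

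\section{Flat blow-ups}\label{sc:flat}

We write $X=(x',y)$, with $x'\in\R^n$ and $y=(x_d,z)$, and we denote by $\xi'$ the first $n$ components of $\xi$. We call the plane $\{x_d=0\}$ and its translates \emph{horizontal}. A blow-up is \emph{flat with density} $\theta>0$ if its limit coincides in $B(0,10)$ with $\theta$ times $\{x_d=0\}$.

Fix a nonincreasing cutoff $\zeta=\zeta(|y|)$, equal to one for $|y|\le3$ and supported in $\{|y|<4\}$. For a function $F(X)$, we denote by $\fib{F}(x')$ the Lebesgue density of the projection of $F\zeta\mu_k$ onto $\R^n$.

\subsection{Preliminary results}
We use the strong constancy lemma of Allard \cite{A86} in the following form (see also \cite{DDG}).

\begin{lemma}\label{allard}
Let $f_k$ be bounded in $L^1_{\rm loc}$ of an open subset of $\R^n$, and let $f_k\to f$ as distributions. Assume that $\nabla f_k=\Div P_k+q_k$, where $P_k\to0$ in $L^1_{\rm loc}$ and $q_k$ is bounded in $L^1_{\rm loc}$. Then $f\in L^1_{\rm loc}$ and $f_k\to f$ locally in measure. If $f_k\ge0$, then $f_k\to f$ in $L^1_{\rm loc}$.
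\end{lemma}

\begin{proof}
After multiplication by a cutoff, we may assume that all the functions are supported in a fixed compact set. Then $f_k=\Delta^{-1}\Div\Div P_k+\Delta^{-1}\Div q_k$. The second term is precompact in $L^1_{\rm loc}$. The first tends to zero as a distribution, and also in measure, by the Calder\'on--Zygmund weak $L^1$ estimate applied to its mollifications. This proves the first claim. For nonnegative functions, convergence in measure and convergence of the integrals imply convergence in $L^1$.
\end{proof}

\begin{lemma}\label{const}
If a blow-up is flat with density $\theta$, then $\fib{|\xi'|^2}\to0$ and $\fib{1}\to\theta$ in $L^1_{\rm loc}(B'(0,4))$.
\end{lemma}

\begin{proof}
The first claim follows from the convergence of $V_k$ to a horizontal plane. For $j\le n$ and $\psi=\psi(x')$,
\[
\cD(\zeta\psi e_j)=\zeta(\partial_j\psi-2\xi_j\,\xi'\cdot\nabla\psi)+\psi S(\nabla\zeta,e_j).
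\]
Since $\fib{|\nabla\zeta|/\zeta}\to0$, we obtain from \eqref{stat} and \eqref{err} that $\nabla\fib{1}=\Div P_k+q_k$ with $P_k,q_k\to0$ in $L^1_{\rm loc}$. We conclude by Lemma \ref{allard}.
\end{proof}

For $x\in\partial E_k$ we define the \emph{flatness}
\[
h_k(x,r):=\frac1r\min_{\Pi}\ \sup\big\{\dist(\exp_x^{-1}\tilde x,\Pi):\tilde x\in\partial E_k\cap B(x,10r)\big\},
\]
where $\Pi$ ranges over the linear hyperplanes of $T_xM$. In the rest of this section we assume:
\begin{itemize}
\item[(F)] The blow-up at $(x_k,r_k)$ is fine, $x_k\in\partial E_k$, and $h:=h_k(x_k,r_k)\to0$.
\end{itemize}
We rotate the coordinates so that $\partial E_k\cap B(0,10)\subset\{|x_d|\le h\}$. By the constancy theorem for stationary varifolds, the blow-up is flat with some density $\theta>0$.

If $|x'|<4$ and $2h\le|y|<4$, then $D\ge c|y|$. By Lemma \ref{basic}(c), in this region $\ud\mu_k\le Ca\,z^{-a}|y|^{2a-2}\ud X$. Using polar coordinates in $y$, we get for every $F\ge0$
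\begin{equation}\label{tail}
\int_{\{|x'|<4,\ 2h\le|y|<4\}}F(x',|y|)\ud\mu_k\le Ca\int_{B'(0,4)}\int_{2h}^4F(x',t)\,t^{a-1}\ud t\ud x'.
\end{equation}

We regard $y$ also as the vector field $x_de_d+z\partial_z$. It satisfies
\begin{equation}\label{sign}
\cD y=a+2|\xi'|^2\ge0 .
\end{equation}
Let $\psi\in C_c^\infty(B'(0,4))$, and let $\eta=\eta(|y|)$ be a cutoff equal to one near $0$ and supported in $\{|y|<4\}$. Testing \eqref{stat} with $\psi^2\eta y$ gives the Pohozaev identity
\begin{equation}\label{poho}
\begin{split}
\int\psi^2\eta\,(a+2|\xi'|^2)\ud\mu_k={}&-\int\psi^2S(\nabla\eta,y)\ud\mu_k\\
&+4\int\psi\eta\,(\xi'\cdot\nabla\psi)(\xi\cdot y)\ud\mu_k+O(a^2).
\end{split}
\end{equation}
Take $\eta=\zeta$. By \eqref{tail}, the first term on the right is $O(a)$, and the integral of $|y|^2$ over $\{|x'|<4,|y|<4\}$ is $O(h^2+a)$. Young's inequality then gives
\begin{equation}\label{tilt}
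\int_{\{|x'|<3\}}\zeta\,|\xi'|^2\ud\mu_k\le C(h^2+a).
\end{equation}

\subsection{Density one below the threshold}

\begin{proposition}\label{single}
Assume {\rm(F)} and $h=o(\sqrt a)$. Then $\theta=1$. Moreover, for large $k$, the function $\chi_{E_k}$ takes different values on the two components of $B(0,10)\cap\{|x_d|>h\}$.
\end{proposition}

\begin{proof}
The function $\chi_{E_k}$ is constant on each component. We may assume that the two values do not depend on $k$, and we call $j\in\{0,\pm1\}$ their difference.

By Lemma \ref{basic}(c) and elliptic estimates, $U_k$ converges locally smoothly in $\{z>0\}$ to a bounded harmonic function $U_\infty$ with the same two boundary values. Let $\vartheta\in(0,\pi)$ be the polar angle of $y$. Subtracting from $U_\infty$ a constant and $\pm j\vartheta/\pi$, we obtain a bounded harmonic function with zero boundary values on $B(0,10)\setminus\{x_d=0\}$. By odd reflection and removability of sets of codimension two, it is smooth up to $B(0,10)$. Hence, with $t=|y|$,
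\begin{equation}\label{model}
|\nabla U_\infty|^2-2|\partial_tU_\infty|^2=\frac{j^2}{\pi^2t^2}+O\Big(\frac1t\Big).
\end{equation}

Fix $\psi\in C_c^\infty(B'(0,3))$ with $\int\psi^2\ud x'=1$. For $\sigma\in(0,1)$ we use \eqref{poho} with $\eta(t)=\zeta(t/\sigma)$, divide by $a$, and let $k\to\infty$.

The lower limit of the left-hand side is at least $\theta$. On the support of $\nabla\eta$ we have $z^a|\nabla U_k|^2\le C(\sigma)z^{-1/2}$. By dominated convergence and \eqref{model}, the first term on the right tends to
\[
-\pi\int_0^\infty\eta'(t)\,t\Big(\frac{j^2}{\pi^2t^2}+O\Big(\frac1t\Big)\Big)\pi t\ud t=j^2+O(\sigma).
\]
By \eqref{tilt} and \eqref{tail}, the second term is at most
\[
Ca^{-1}(h^2+a)^{1/2}(h^2+a\sigma^2)^{1/2}=C\sigma+o(1).
\]
Letting $\sigma\to0$, we obtain $\theta\le j^2$. Since $\theta>0$, it follows that $|j|=1$ and $\theta\le1$.

It remains to prove $\theta\ge1$. We now know that $E_k$ converges to a half-space in $B:=B(0,1)$. The $\Gamma$-liminf inequality of \cite{ADM} gives
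\[
\liminf_{k\to\infty}\ a\int_{E_k\cap B}\int_{B\setminus E_k}|x-\tilde x|^{-d-s_k}\ud\tilde x\ud x\ge\omega_n\,\mathcal H^n(B\cap\{x_d=0\})=\omega_n^2 .
\]
Let $\phi$ be a cutoff in $\{|X|<2\}$ which equals one on $B$. Then
\[
\pi a\int z^a|\nabla(\phi U_k)|^2=\int\phi^2\ud\mu_k+o(1).
\]
By \eqref{trace}, we get $\theta\int_{\R^n}\phi(x',0)^2\ud x'\ge\omega_n$. Letting the trace of $\phi$ decrease to $\chi_{\overline B}$ gives $\theta\ge1$.
\end{proof}

\subsection{Improvement of flatness above the threshold}
Condition \eqref{nosplit} below says that, near most points, the surface does not split into several sheets between the scales $1$ and $a$.

\begin{proposition}\label{decay}
There is $\tau\in(0,\frac1{10})$, depending only on $d$, with the following property. Assume {\rm(F)}, that $\liminf_k h/\sqrt a>0$, and that in the rescaled variables
\begin{equation}\label{nosplit}
\int_{B^+(0,4)}\big(\Theta_k(x,1)-\Theta_k(x,a)\big)\ud\mu_k(x,z)\to0 .
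\end{equation}
Then $h_k(x_k,\tau r_k)\le\frac12h_k(x_k,r_k)$ for all large $k$.
\end{proposition}

\begin{proof}
It is enough to prove the conclusion along a subsequence of any given subsequence. Note that $a=O(h^2)$, so that $a=o(h)$.

\vskip4pt
\textit{Step 1. The mean height converges to a harmonic function.}
Set $f_k:=\fib{1}$ and $m_k:=\fib{x_d}/h$. By \eqref{tail},
\begin{equation}\label{dom}
|m_k|\le2f_k+Ca/h\quad\text{in }B'(0,3).
\end{equation}
By Lemma \ref{const}, we may assume that $m_k$ converges weakly to $\theta H$, where $|H|\le2$. For $j\le n$ and $\psi\in C_c^\infty(B'(0,3))$,
\[
\cD(\zeta x_d\psi e_j)=\zeta x_d(\partial_j\psi-2\xi_j\,\xi'\cdot\nabla\psi)-2\zeta\psi\,\xi_d\xi_j+x_d\psi S(\nabla\zeta,e_j).
\]
We insert this in \eqref{stat} and divide by $h$. By \eqref{tilt}, the integrals of $\zeta|\xi'|^2$ and $\zeta|\xi'|$ are $O(h^2)$ and $O(h)$ respectively. With \eqref{err} and \eqref{tail}, this gives $\nabla m_k=\Div P_k+q_k$, where $\|P_k\|_{L^1}\le Ch$ and $\|q_k\|_{L^1}\le C$. By Lemma \ref{allard} and \eqref{dom}, $m_k\to\theta H$ in $L^1_{\rm loc}(B'(0,3))$.

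Since $S$ is symmetric,
\[
\cD(x_d\nabla\psi-\psi e_d)=x_d\big(\Delta\psi-2\nabla^2\psi(\xi',\xi')\big).
\]
Testing \eqref{stat} with $\zeta(x_d\nabla\psi-\psi e_d)$, we get $\int m_k\Delta\psi\ud x'=O(h+a/h)\to0$. Hence $H$ is harmonic.

\vskip4pt
\textit{Step 2. The function $x_d/h-H(x')$ tends to zero in $\mu_k$-measure on $\{|x'|<2,\ |y|<2\}$.}
Let $\bar f_k(x')$ and $\bar m_k(x')$ be the averages of $f_k$ and $m_k$ over $B'(x',a)$. They converge to $\theta$ and $\theta H$ in $L^1(B'(0,2))$. Since $f_k$ is equi-integrable, they also converge in $\mu_k$-measure. By \eqref{tail}, the region $|y|\ge2h$ has measure $O(a|\log a|)$. In the region $|y|<2h$ we have $\Theta_k(x,1)\to\theta$ uniformly.

We combine these facts with \eqref{nosplit} and with $a^a\to1$. Outside a set of $\mu_k$-measure $o(1)$, the points $(x,z)$ satisfy $|x_d|<2h$ and, uniformly,
\begin{gather*}
\bar f_k(x')=\theta+o(1),\qquad\bar m_k(x')=\theta H(x')+o(1),\\
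\mu_k(B^+(x,a))=(\theta+o(1))\,\omega_na^n .
\end{gather*}
At such a point, the half-ball $B^+(x,a)$ carries all the $\zeta\mu_k$-mass of the cylinder over $B'(x',a)$, up to $o(a^n)$. To compute $\bar m_k(x')$, we split the cylinder into three parts: the half-ball, the rest of the region $|y|<2h$, and the remainder, where we use \eqref{tail}. We obtain
\[
h\,\bar m_k(x')=(\theta+o(1))(x_d+O(a))+o(h)+O(a).
\]
Thus $x_d/h=H(x')+o(1)$, as claimed.

\vskip4pt
\textit{Step 3. The convergence is uniform on $\partial E_k\cap B(0,1)$.}
Let $p_k\in\partial E_k\cap B(0,1)$ with $p_k'\to p'$, and set
\[
w:=(x_d-hH(p'))^2+z^2,\qquad R:=X-(p_k,0),\qquad\rho:=|R| .
\]
As in \eqref{sign}, $\cD(\nabla w)\ge0$. For fixed $\sigma\in(0,\frac12)$ we define
\[
\phi(\rho):=\big(\max\{\rho,a\}^{-n-a}-\sigma^{-n-a}\big)_+,\qquad
Z:=w\,\phi(\rho)R+\Big(\int_\rho^\infty t\phi(t)\ud t\Big)\nabla w .
\]
When we compute $\cD Z$ by \eqref{prod}, the two terms containing $S(\nabla w,R)$ cancel. Since $\phi'\le0$ and $S(R,R)\le\rho^2$, we get
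\[
\cD Z\ge w\big((n+a)\phi+\rho\phi'\big)=(n+a)\,w\,\big(a^{-n-a}\chi_{\{\rho<a\}}-\sigma^{-n-a}\chi_{\{\rho<\sigma\}}\big).
\]
Moreover $|Z|+|\nabla Z|\le C\max\{\rho,a\}^{-n-a}$, and the integral of this function over $\{\rho<\sigma\}$ is $O(|\log a|)$ by Lemma \ref{basic}(a). Therefore \eqref{stat} and \eqref{err} yield
\begin{equation}\label{mean}
a^{-n-a}\int_{\{\rho<a\}}w\ud\mu_k\le\sigma^{-n-a}\int_{\{\rho<\sigma\}}w\ud\mu_k+Ca^2|\log a| .
\end{equation}

By Lemma \ref{basic}(b), the left-hand side is at least $c\,(|p_{k,d}-hH(p')|-a)_+^2$. We estimate the integral on the right in two regions.
\begin{itemize}
\item Where $|y|\ge2h$ we have $w\le C|y|^2$. By \eqref{tail}, this region contributes at most $Ca\sigma^{n+2}$.
\item Where $|y|<2h$, the term $z^2$ contributes $O(ah^2)$, because $|\nabla U_k|\le C/z$. By Step 2 and the Lipschitz continuity of $H$ on $B'(0,2)$, the other term contributes at most $(C\sigma^{n+2}+o(1))h^2$.
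\end{itemize}
Dividing \eqref{mean} by $h^2$, we find $\limsup_k|p_{k,d}/h-H(p')|\le C\sigma$. Since $\sigma$ is arbitrary, the claim follows.

\vskip4pt
\textit{Step 4.} Since $0\in\partial E_k$, Step 3 gives $H(0)=0$. As $H$ is harmonic and $|H|\le2$, every $x\in\partial E_k\cap B(0,10\tau)$ satisfies
\[
|x_d-h\nabla H(0)\cdot x'|\le(C(d)\tau^2+o(1))\,h .
\]
Hence $h_k(x_k,\tau r_k)\le(C(d)\tau+o(1))h$, and we choose $\tau$ with $C(d)\tau\le\frac14$.
\end{proof}

\section{Proof of integrality}\label{sc:int}

The following proposition is the main step. Its second part will be used in Section \ref{sc:ind}.

\begin{proposition}\label{integer}
Consider a blow-up, not necessarily fine, which is flat with density $\theta$.
\begin{itemize}
\item[(i)] The density $\theta$ is an integer.
\item[(ii)] There are sets $G_k\subset B'(0,1)$ with $|B'(0,1)\setminus G_k|\to0$ and the following property. If $z_k>0$ and $\limsup_kz_k^{a_k}<1$, then for large $k$ and every $x'\in G_k$ the function $U_k(x',\cdot,z_k)$ takes all values in $[\frac14,\frac34]$ on the interval $(-1,1)$.
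\end{itemize}
\end{proposition}

\begin{proof}
All lengths refer to the given blow-up.

\vskip4pt
\textit{Step 1. Choice of the scales and of $G_k$.}
Let $\lambda:=\exp(-|\log a|^2)$ and $J:=\lceil|\log a|\rceil$. Note that $\lambda\le a$ for large $k$. Since $\Theta_k$ is bounded and monotone in the radius, there is $j=j_k\in\{1,\dots,J\}$ such that
\[
\delta_k(x):=\Theta_k(x,\lambda^{3j})-\Theta_k(x,\lambda^{3j+3})\quad\text{satisfies}\quad\int_{B^+(0,8)}\delta_k\ud\mu_k\le\frac CJ .
\]
Set $\ell:=\lambda^{3j+2}$ and $I_k:=[\ell,\ell/\lambda]$. For $t\in I_k$, the oscillation of $\Theta_k(x,\cdot)$ on $[\lambda t,t/\lambda]$ is at most $\delta_k(x)$. Moreover,
\begin{equation}\label{short}
a|\log\ell|\le Ca|\log a|^3\to0,
\end{equation}
so that $t^a\to1$ uniformly for $t\in[\ell,1]$.

By Lemma \ref{const}, $F_k:=|\fib{1}-\theta|+\fib{|\xi'|^2+\delta_k}$ tends to zero in $L^1(B'(0,2))$. By the weak $L^1$ estimate for the maximal function, there are $\eta_k\to0$ and $G_k\subset B'(0,1)$ such that $|B'(0,1)\setminus G_k|\to0$ and
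\begin{equation}\label{max}
\int_{B'(x',t)}F_k\le\eta_kt^n\qquad\text{for all }x'\in G_k,\ t\le1 .
\end{equation}
Fix any sequence $q_k\in G_k$, and set
\[
P_k(t):=\partial E_k\cap B(0,8)\cap\{|x'-q_k|\le3t\}.
\]
By the Hausdorff convergence, $x_d\to0$ uniformly on these sets.

\vskip4pt
\textit{Step 2. If $x_k\in P_k(\ell)$, then the blow-up at $(x_k,\ell)$ converges to $\{x_d=0\}$ with density one.}
Let $t_k\in I_k$ be arbitrary. The blow-up at $(x_k,t_k)$ is fine. We choose its normal coordinates so that the rescaled change of chart tends to the identity. By \eqref{max} and \eqref{short}, in this blow-up
\begin{equation}\label{small}
\int_{B^+(0,K)}(|\xi'|^2+\delta_k)\ud\mu_k\to0\qquad\text{for every }K>0 .
\end{equation}
In particular \eqref{nosplit} holds. The limit varifold is stationary with horizontal tangent planes, so it is invariant under horizontal translations. Since its density is bounded below, it is a locally finite sum of horizontal planes, one of which contains the origin.

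Using \eqref{small} for $t_k=\ell$, we find points $\tilde x_k\in B(x_k,\ell)$ with $\delta_k(\tilde x_k)\to0$. We may assume that $\Theta_k(\tilde x_k,\ell)\to\theta_*$. Then $\Theta_k(\tilde x_k,Kt_k)\to\theta_*$ for every $K>0$ and every choice of $t_k\in I_k$. So the limit varifold has a point at which the mass ratio equals $\theta_*$ for all radii. It must therefore be a single plane, with density $\theta_*$. In particular $h_k(x_k,t_k)\to0$, and (F) holds for every choice of $t_k$.

We claim that $\inf_{t\in I_k}h_k(x_k,t)=o(\sqrt a)$. Otherwise, along a subsequence, $h_k(x_k,t)\ge c\sqrt a$ on $I_k$. Proposition \ref{decay} then applies to every choice of $t_k$. Hence, for large $k$,
\[
h_k(x_k,\tau t)\le\tfrac12h_k(x_k,t)\qquad\text{for all }t\in I_k .
\]
Starting from $t=\ell/\lambda$, we can iterate this $\lfloor|\log a|^2/|\log\tau|\rfloor$ times inside $I_k$. We reach a scale at which the flatness is smaller than $a$, a contradiction.

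By the claim, Proposition \ref{single} applies to some sequence $t_k^*\in I_k$. It gives $\theta_*=1$.

\vskip4pt
\textit{Step 3. Counting the sheets.}
Let $t\in[\ell,\frac1{10}]$. Every half-ball of radius $t$ centered on $P_k(t)$ has measure at least $ct^n$, by Lemma \ref{basic}(b) and \eqref{short}. The cylinder over $B'(q_k,5t)$ has $\zeta\mu_k$-measure at most $Ct^n$, by \eqref{max}. Therefore
\begin{equation}\label{cover}
\text{$P_k(t)$ is covered by at most $C$ balls of radius $2t$.}
\end{equation}

Let $Q_k:=\{|x'-q_k|<\ell,\ |y|<4\}$. By \eqref{cover}, the set $Q_k\cap\{t\le D<\frac32t\}$ is contained in at most $C$ sets of the form $\{|x_d-\text{const}|\le4t,\ z\le2t\}$. By Lemma \ref{basic}(c), its measure is at most $Ca\ell^n$. The same bound holds for $Q_k\cap\{D\ge\frac1{10}\}$. Summing over a geometric sequence of values of $t$ and using \eqref{short}, we get
\begin{equation}\label{rest}
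\mu_k(Q_k\cap\{D\ge\ell\})\le Ca|\log\ell|\,\ell^n=o(\ell^n).
\end{equation}

By \eqref{cover} with $t=\ell$, after passing to a subsequence we find $K>0$ and points $x_k^1,\dots,x_k^N\in P_k(\ell)$ such that
\[
|x_k^i-x_k^{i'}|/\ell\to\infty\ \text{ for }i\ne i',\qquad P_k(\ell)\subset\bigcup_{i=1}^NB(x_k^i,K\ell).
\]
For large $k$ the half-balls $B^+(x_k^i,(K+5)\ell)$ are disjoint and cover $Q_k\cap\{D<\ell\}$. By Step 2, each of them meets $Q_k$ in a set of measure $(1+o(1))\omega_n\ell^n$. On the other hand, $\int_{Q_k}\zeta\ud\mu_k=(\theta+o(1))\omega_n\ell^n$ by \eqref{max}. Together with \eqref{rest}, this gives $\theta=N$ and proves (i).

\vskip4pt
\textit{Step 4. Proof of (ii).}
Since $\theta>0$, we have $N\ge1$. Let $t_k^*$ be the scale found in Step 2 for the point $x_k^1$. By Proposition \ref{single}, one of the two points $(q_k,x^1_{k,d}\pm t_k^*)$ lies in $E_k$ and the other in $E_k^c$. Both are at distance at least $t_k^*/2\ge\ell/2$ from $\partial E_k$.

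By \eqref{short} and the assumption on $z_k$, we have $z_k/\ell\to0$. By Lemma \ref{basic}(c), the values of $U_k(\cdot,z_k)$ at these two points tend to $1$ and $0$. This holds along a subsequence of any given sequence $q_k\in G_k$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Since $V$ is rectifiable, at $\|V\|$-almost every point $x$ its dilations converge to a plane with multiplicity equal to the density $\theta(x)$. A diagonal argument gives a blow-up of $E_k$ which is flat with density $\theta(x)$. By Proposition \ref{integer}(i), $\theta(x)$ is an integer.
\end{proof}

\section{Bounded Morse index and applications to min-max}\label{sc:ind}

In this section $E_k\in\cA_p^{s_k}$.

\subsection{Proof of the index bound}
We pass to the limit in the second inner variation, as done for the Allen--Cahn energy in \cite{Le,Ga}.

\begin{proof}[Proof of Theorem \ref{mainindex}(i)]
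Consider a $(p+1)$-dimensional space of compactly supported normal fields on $\reg V$. We extend them to $M$ by parallel transport along normal geodesics, with a cutoff in a thin tubular neighborhood. The extended fields $Z$ satisfy $\nabla_\nu Z=0$ almost everywhere with respect to $V$.

Let $\Phi_t$ be the flow of such a field. Let $J_t$ be its Jacobian, and let $A_t$ be the inverse transpose of its differential. The energy of $U_k(\Phi_t^{-1}(x),z)$ is
\[
\mathcal F_k(t):=\pi a\int z^a\big(|A_t\nabla_xU_k|^2+|\partial_zU_k|^2\big)J_t .
\]
We have $\mathcal F_k(t)\ge\cP_{s_k}(\Phi_t(E_k))$, with equality at $t=0$. By \eqref{index}, $\mathcal F_k''(0)\ge0$ for some field $Z_k$ of unit norm in our space. We may assume that $Z_k\to Z\ne0$. By Theorem \ref{main}(i) and \eqref{equi}, the flow of $Z$ satisfies $\mathcal F''(0)\ge0$, where
\[
\mathcal F(t):=\frac12\int(|A_t\nu|^2+1)J_t\ud V=\int|A_t\nu|J_t\ud V+\frac12\int(|A_t\nu|-1)^2J_t\ud V .
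\]
The first term on the right is the mass of $(\Phi_t)_\#V$. The second is $O(t^4)$, because $\frac{\mathrm d}{\mathrm dt}|A_t\nu|\big|_{t=0}=-\nu\cdot\nabla_\nu Z=0$. So the second variation of $V$ is not negative definite on our space. The density of $V$ is constant on each component of $\reg V$, so it does not affect the index.
\end{proof}

\subsection{Proof of regularity}
A \emph{classical singularity} of $V$ is a point near which $\spt\|V\|$ is a union of three or more $C^{1,\alpha}$ hypersurfaces with a common $(d-2)$-dimensional boundary $\Gamma$, which meet only along $\Gamma$. By the Hopf boundary lemma, no two of them have the same tangent half-plane at a point of $\Gamma$. We shall use the following theorem.

\begin{theorem}[\cite{W}]\label{wick}
Let $d\ge3$, and let $V$ be a stationary integral $n$-varifold in an open subset of $M$. Assume that $\reg V$ is stable and that $V$ has no classical singularities. Then $\sing V$ is empty if $d\le7$, and has Hausdorff dimension at most $d-8$ if $d\ge8$.
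\end{theorem}

To exclude classical singularities we use an inequality of Sternberg--Zumbrun type \cite{SZ}. For extension problems it goes back to \cite{SV}.

\begin{lemma}\label{SZ}
Let $E\in\cA_p^s$ and $Y:=\nabla_xU$. Among any $p+1$ disjoint half-balls there is one such that
\[
\int_{\{Y\ne0\}}z^a|Y|^2|\nabla\nu|^2\phi^2\le\int z^a|Y|^2\big(|\nabla\phi|^2+C\phi^2\big)
\]
for every smooth $\phi$ supported in it, not necessarily vanishing at $z=0$. The constant $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $v_\ep$ be the approximating critical points of \eqref{AC}, which are smooth, and let $Y_\ep$ be the $x$-gradient of the extension of $v_\ep$. Consider the quadratic form
\[
\mathcal Q(\Psi):=\int z^a|\nabla\Psi|^2+\beta_s\ep^{-s}\int_MW''(v_\ep)\Psi^2 .
\]
It is at least $\beta_s$ times the second variation of \eqref{AC} at the trace of $\Psi$, and it is additive on functions with disjoint supports. By the index bound, it is nonnegative in one of the half-balls. Along a subsequence, this half-ball does not depend on $\ep$.

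Differentiating the equation of the extension gives
\[
\Div(z^a\nabla Y_\ep)=z^a\operatorname{Ric}(Y_\ep),\qquad z^a\partial_zY_\ep\big|_{z=0}=\beta_s\ep^{-s}W''(v_\ep)Y_\ep .
\]
We multiply by $\phi^2Y_\ep$, integrate by parts, and use the result to eliminate the boundary term in $\mathcal Q(\phi|Y_\ep|)\ge0$. We obtain
\[
\int z^a\phi^2\big(|\nabla Y_\ep|^2-|\nabla|Y_\ep||^2+\operatorname{Ric}(Y_\ep,Y_\ep)\big)\le\int z^a|Y_\ep|^2|\nabla\phi|^2 .
\]
As $\ep\to0$, $Y_\ep\to2Y$ strongly in the weighted $L^2$ space and locally smoothly in $\{z>0\}$. Where $Y\ne0$ we have $|\nabla Y|^2-|\nabla|Y||^2=|Y|^2|\nabla\nu|^2$. We conclude by Fatou's lemma.
\end{proof}

The next proof follows the slicing argument of \cite{TW}. Proposition \ref{integer}(ii) allows us to apply it to the level sets of $U_k$ at a single height.

\begin{proposition}\label{noclass}
The varifold $V$ has at most $p$ classical singularities. In particular, if $d\ge3$ it has none.
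\end{proposition}

\begin{proof}
If $d\ge3$, classical singularities are not isolated, so the second claim follows from the first. Assume by contradiction that there are $p+1$ of them.

\vskip4pt
\textit{Step 1. Blow-up.}
By Lemma \ref{SZ}, along a subsequence the measures $a z^a|Y_k|^2|\nabla\nu_k|^2\ud X$ are bounded near one of these points. Let $\varpi$ be their limit. Since $\mathcal H^{d-2}(\Gamma)>0$, there is $x_0\in\Gamma$ with $\varpi(\overline{B^+}(x_0,r))=O(r^{d-2})$. Hence $r^{3-d}\varpi(\overline{B^+}(x_0,r))\to0$.

By a diagonal argument we obtain a blow-up such that
\begin{equation}\label{curv}
a\int_{B^+(0,4)}z^a|Y_k|^2|\nabla\nu_k|^2\to0,
\end{equation}
and whose limit is the tangent cone to $V$ at $x_0$. We write $x=(x^\flat,x^\sharp)\in\R^2\times\R^{d-2}$. The support of the cone is $\mathcal C\times\R^{d-2}$, where $\mathcal C\subset\R^2$ is a finite union of at least three rays. Two of these rays have unit directions $v_1,v_2$ which are not parallel.

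\vskip4pt
\textit{Step 2. Choice of the height.}
Since $az^a\ud z=z\ud(z^a)$, by \eqref{curv} there is $z_k$ such that $\frac14\le z_k^a\le\frac12$ and
\[
z_k\int_{B(0,2)}|Y_k|^2|\nabla\nu_k|^2(x,z_k)\ud x\to0 .
\]
Let $u_k:=U_k(\cdot,z_k)$ and $T_k:=B(0,2)\cap\{\frac14\le u_k\le\frac34\}$. By Lemma \ref{basic}(c), $T_k$ lies within distance $Cz_k$ of $\partial E_k$. By Lemma \ref{basic}(b), it is covered by $Cz_k^{-n-a}$ balls of radius $Cz_k$, so that $|T_k|\le Cz_k$. The Cauchy--Schwarz inequality and the bound $|Y_k|\le C/z_k$ give, with $\ep_k$ as in \eqref{err},
\begin{equation}\label{L1}
\int_{T_k}|Y_k|\big(|\nabla\nu_k|+\ep_k\big)(x,z_k)\ud x\to0 .
\end{equation}

\vskip4pt
\textit{Step 3. Slicing.}
Let $\kappa$ be the Euclidean curvature of the level curves of $u_k(\cdot,x^\sharp)$, and let $\nabla^\flat$ be the gradient in $x^\flat$. If $e$ is the unit tangent to such a curve, then
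\[
|\kappa|\,|\nabla^\flat u_k|=\frac{|\nabla^\flat u_k\wedge\partial_e\nabla^\flat u_k|}{|\nabla^\flat u_k|}\le C|Y_k|\big(|\nabla\nu_k|+\ep_k\big),
\]
because the derivative of the factor $|Y_k|$ drops out of the wedge product. By the coarea formula and \eqref{L1}, the total curvature of the level set $\{u_k(\cdot,x^\sharp)=t\}$ in the unit disc tends to zero on average over $|x^\sharp|<1$ and $t\in[\frac14,\frac34]$.

Near each of the points $(v_i/2,0)$ the blow-up is flat, after a fixed similarity. We apply Proposition \ref{integer}(ii) there. The lines appearing in that statement lie in the planes $\{x^\sharp=\text{const}\}$. By the theorems of Fubini and Sard, we can therefore choose $x_k^\sharp$ and a regular value $t_k\in[\frac14,\frac34]$ of $u_k(\cdot,x_k^\sharp)$ with two properties. The corresponding level set has total curvature $o(1)$ in the unit disc, and it meets small fixed neighborhoods of both $v_1/2$ and $v_2/2$.

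Consider a component of this level set which meets the neighborhood of $v_i/2$. Its total curvature tends to zero, so it is not closed, and it converges in $C^1$ to a chord of the disc. The chord is contained in $\mathcal C$, because $T_k$ is close to $\partial E_k$. It is therefore the diameter parallel to $v_i$. For large $k$, the two curves obtained for $i=1,2$ cross at a nonzero angle. This is impossible for a regular level set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainindex}(ii)]
If $d=2$, a stationary integral varifold is a finite geodesic network \cite{AA}. Its junctions are classical singularities, and we conclude by Proposition \ref{noclass}.

Let $d\ge3$ and $x\in\sing V$. Suppose that $\reg V$ is unstable in every ball around $x$. Compact subsets of $\reg V$ avoid $x$, so we can find $p+1$ fields with disjoint supports and negative second variation. This contradicts Theorem \ref{mainindex}(i). Hence $\reg V$ is stable near $x$. By Theorem \ref{main} and Proposition \ref{noclass}, Theorem \ref{wick} applies in a neighborhood of every singular point.
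\end{proof}

\subsection{Applications to min-max}
The following result is proved in \cite{CFS}. For every $p\ge1$ and $s\in(\frac12,1)$, a $p$-parameter min-max construction for \eqref{AC} produces a set $E_p^s\in\cA_p^s$ with
\[
C^{-1}p^{s/d}\le\cP_s(E_p^s)\le Cp^{s/d},
\]
where $C$ depends only on $M$. Theorems \ref{main} and \ref{mainindex} apply to these sets and give their classical limit. For $d=3$ this is due to Florit-Simon \cite{FS}, with a stronger mode of convergence.

\begin{corollary}
Let $d\ge3$ and $p\ge1$. Every sequence $s_k\to1^-$ has a subsequence along which $\partial E_p^{s_k}$ converges in the Hausdorff distance to a closed set $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] If $d\le7$, then $\Sigma$ is a smooth closed embedded minimal hypersurface. If $d\ge8$, it is a smooth embedded minimal hypersurface outside a closed set of dimension at most $d-8$.
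\item[(ii)] The regular part of $\Sigma$ has Morse index at most $p$.
\item[(iii)] The components $\Sigma_i$ of the regular part carry positive integer multiplicities $m_i$ such that the associated varifolds converge to $\sum_im_i\Sigma_i$, and
\[
C^{-1}p^{1/d}\le\sum_im_i\mathcal H^{d-1}(\Sigma_i)=\lim_{k\to\infty}\cP_{s_k}(E_p^{s_k})\le Cp^{1/d}.
\]
\end{itemize}
\end{corollary}

\end{document}
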